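\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\End}{\op{End}}
\newcommand{\Cone}{\op{Cone}}
\newcommand{\res}{\op{res}}
\newcommand{\ev}{\op{ev}}
\newcommand{\id}{\op{id}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\db}{\bar\partial}
\newcommand{\Dc}{D^b_{coh}}
\newcommand{\pf}{\par\smallskip\noindent{\bf Proof.}\ }
\newcommand{\epf}{\hfill$\Box$\par}
\def\punkt{\par\medskip\refstepcounter{subsubsection}
  \noindent{\bf \thesubsubsection.\ }}
\numberwithin{equation}{section}

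\begin{document}
\title{Non-formal quantizations of compact complex manifolds
and of Fourier-Mukai transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

To first order, the coherent derived category of a compact complex
manifold has three kinds of deformations. One can move the complex
structure, turn on a gerbe, or make the product of functions
non-commutative. Fourier-Mukai equivalences mix the three kinds.
Arinkin, Block and Pantev \cite{ABP} proved that an equivalence
nevertheless carries each formal quantization of a manifold to a
formal quantization of its partner.

Complex structures and gerbes vary in holomorphic families. A
$\star$-product, however, is a divergent series, and it gives a category
only over the formal neighborhood of $\hbar=0$. One wants this category
at complex values of $\hbar$, where it should describe branes on a
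generalized complex manifold \cite{Ka,Gu}. Block \cite{Bl} proposed to
construct it by deforming the Dolbeault algebra. His program has
recently been carried out for tori \cite{AB,ACHRW}. Antweiler and Block
\cite[Introduction]{AB} record as open whether a general holomorphic
Poisson bivector gives a non-formal deformation of the Dolbeault algebra,
even as an $A_\infty$-algebra.

\subsection{Results}

We construct such deformations for all compact complex manifolds, and we
show that Fourier-Mukai transforms extend to them. The manifolds need
not be algebraic or K\"ahler. Put
\[
HT^p(X)=\bigoplus_{i+j=p}H^i(X,\wedge^jT_X),
\]
and let $A_X$ be a Sobolev completion of the Dolbeault algebra of $X$.
A \emph{convergent quantization} $\X$ of $X$ over an analytic germ $S$ is a
holomorphic family of curved $A_\infty$-structures on $A_X$ with a growth
condition on the operations. Each point $s\in S$ near the origin has a
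triangulated category $D(\X_s)$, made of twisted complexes of bounded
size. Precise forms of the following statements are
Theorems~\ref{thm:A} and~\ref{thm:B}.

\medskip\noindent
{\bf Theorem A.} {\it Let $X$ be a compact complex manifold.
\begin{itemize}
\item There is a convergent quantization of $X$, over a germ $S_X$ with
tangent space $HT^2(X)$, from which all others are obtained by pullback.
The germ $S_X$ is isomorphic to the Kuranishi space of $X$ as a generalized
complex manifold.
\item Every formal $\star$-quantization of $X$ is a formal pullback of this
family. Every holomorphic Poisson structure on $X$ is the first order term of
a convergent quantization over a disc.
\item For each convergent quantization, $D(\X_0)\simeq\Dc(X)$, and the
nearby categories $D(\X_s)$ have finite dimensional spaces of morphisms.
\end{itemize}}

\noindent
{\bf Theorem B.} {\it Let $X$ and $Y$ be compact complex manifolds, and let
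$P\in\Dc(Y\times X)$ define a fully faithful functor
$\Phi:\Dc(Y)\to\Dc(X)$. Let $\X$ be a convergent quantization of $X$.
\begin{itemize}
\item There are a convergent quantization $\Y$ of $Y$ and a holomorphic family
of functors $\Phi_s:D(\Y_s)\to D(\X_s)$ extending $\Phi$. They are unique up
to isomorphism.
\item For all $s$ in a neighborhood of the origin, $\Phi_s$ is fully faithful.
It is an equivalence if $\Phi$ is one, and in that case $S_X\simeq S_Y$.
\end{itemize}}

In the last statement one neighborhood serves for all objects, including
those that exist only at a single value of $s$.

\subsection{Organization of the paper}

Section~\ref{sec:results} gives the definitions and reduces the construction
to a statement about Hochschild cochains. Section~\ref{sec:gen} collects facts
about superconnections and kernels. Section~\ref{sec:defo} solves the
Maurer-Cartan equation. Section~\ref{sec:coho} proves the statement about
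cochains and compares convergent quantizations with formal ones.
Section~\ref{sec:fibers} treats the categories at non-zero parameters.

\subsection{Relation to other works}

The formal counterpart of Theorem~B is due to Toda \cite{To} to first order
for projective varieties, to Ben-Bassat, Block and Pantev \cite{BBP} for tori,
and to \cite{ABP} for kernels that are sheaves. We follow \cite{ABP} in
splitting the proof into deformation theory and a vanishing theorem. Keller
\cite{Ke} introduced the transport of Hochschild cochains along a fully faithful
bimodule. Antweiler \cite{An} showed that the continuous Hochschild complex of
the Dolbeault algebra has the formal deformation theory of the generalized
complex manifold $X$. Section~\ref{ss:formal} is the analogue of his theorem
for our class of cochains.

The known non-formal quantizations come from explicit formulas, as for
elliptic algebras \cite{ATV}, toric varieties \cite{BG} and tori
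\cite{AB,ACHRW}. The paper \cite{AB} proves non-formal Fourier-Mukai duality for
tori. It also proves regularity and finiteness theorems that overlap with
Section~\ref{sec:gen}; we give proofs because we need a uniform bound.
Convergent $A_\infty$-structures have been used to study objects on a fixed
manifold, see \cite{Tu,vG}. The use of twisted resolutions of the diagonal goes
back to Toledo and Tong \cite{TT}.

Two obstacles separate the formal theory from the convergent one. First, the
Gerstenhaber bracket is unbounded on convergent cochains, so Kuranishi's
argument does not apply as it stands. Second, $\Dc(X)$ has in general no
generator, so one cannot pass to a finite dimensional algebra. The first is
overcome in Proposition~\ref{prop:solve}, and the second by a dilation argument
in Proposition~\ref{prop:diag}.

\subsection{Extensions and generalizations}

Several questions remain open. The isomorphism of $S_X$ with the generalized
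complex Kuranishi space comes from Artin approximation and is not canonical. We
do not prove that the formal isomorphism given by a formality morphism converges;
compare the conjectures in \cite{Ko2}. Our results are local in the parameter,
and we do not compare our categories for tori with those of \cite{AB}. Finally,
we do not claim that the deformed operations preserve smooth forms. Passing to the
Sobolev completion does not change the undeformed category.

\subsection{Notation}

\punkt Manifolds are connected. A graded Banach space has finitely many non-zero
components. Linear maps and homotopies between Banach spaces are bounded, and
$\otimes$ is the completed projective tensor product. We use the Koszul sign
rule, and $[\ ,\ ]$ is the graded commutator.

\punkt We use two standard tools. The \emph{Mittag-Leffler lemma} says that the
limit of a sequence of Fr\'echet complexes, whose transition maps are
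quasi-isomorphisms with dense image, is quasi-isomorphic to each term. For the
\emph{perturbation lemma}, let $i,p$ be chain maps with $pi=1$, and let
$[d,h]=1-ip$, $h^2=0$, $hi=0$, $ph=0$. If $(d+b)^2=0$ and $1+bh$ is invertible, then
\[
(1+hb)^{-1}i,\qquad p(1+bh)^{-1},\qquad h(1+bh)^{-1}
\]
are data of the same kind for the differentials $d+b$ and $d+p(1+bh)^{-1}bi$.

\section{Formulation of main results}\label{sec:results}

\subsection{Convergent quantizations}

\punkt Let $X$ be compact of dimension $n$. Fix an integer $l>3n$ and put
\[
A=A_X=\bigoplus_q H^{l-q}(X,\wedge^{0,q}),\qquad \bar A=A/\C,
\]
where $H^k$ is the $L^2$ Sobolev space. The product and $\db$ are bounded, so $A$
is a Banach dg algebra. A closed coordinate ball $U$ has an algebra $A_U$ defined
in the same way.

\punkt A {\bf cochain} of degree $p$ with values in a graded Banach space $M$ is
a sequence of maps $\phi_k:A[1]^{\otimes k}\to M$ of degree $p$, $k\ge0$. Put
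\[
\|\phi\|_r=\sum_k\|\phi_k\|r^k.
\]
We treat $\phi$ as a function $\phi(a)=\sum\phi_k(a,\dots,a)\in M\otimes T$ of
$a\in(A\otimes T)^1$, where $T$ is a variable graded Banach algebra. Its values on
strictly triangular matrices determine all $\phi_k$. Elements $\gamma\in T^1$ are
called scalars. The cochain is {\bf normalized} if $\phi(a+\gamma)=\phi(a)$,
that is, if it is defined on $\bar A$. Let $C_r(A,M)$ consist of the normalized
cochains with $\|\phi\|_r<\infty$. It is a Banach space in each degree. Elements
of $C(A,M)=\bigcap_rC_r(A,M)$ are called {\bf entire}.

\punkt A cochain $\psi$ with values in $A$ acts on cochains as a vector field.
Define the derivation $L_\psi$, of degree $|\psi|-1$, by
\[
\phi(a-\varepsilon\psi(a))=\phi(a)+\varepsilon(L_\psi\phi)(a).
\]
Here and below $\varepsilon$ is a central parameter of the appropriate degree with
$\varepsilon^2=0$. Up to sign, $L_\psi\phi$ is the Gerstenhaber insertion of
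$\psi$ in $\phi$. For $r<r'$,
\begin{equation}\label{eq:loss}
\|L_\psi\phi\|_r\le (r'-r)^{-1}\|\psi\|_r\|\phi\|_{r'}.
\end{equation}

Put $\mu(a)=\db a+a^2$. If $M$ is a dg bimodule, the Hochschild differential is
\[
d=L_\mu+\delta,\qquad \delta_ax=d_Mx+[a,x].
\]
Let $m=\mu+\xi$, with $\xi$ normalized of degree $2$. Then $m$ is a strictly unital
curved $A_\infty$-structure exactly when $\cR=\cR(m):=L_mm$ vanishes. For every $\xi$,
\begin{equation}\label{eq:bianchi}
L_m^2=L_\cR,\qquad \cR=(d+L_\xi)\xi,\qquad (d+L_\xi)\cR=L_\cR\xi .
\end{equation}
The first identity is checked on the cochain $a$, and the third follows by applying
it to $m$. The linearization $\delta^m$ of $m$ is defined by
$m(a+\varepsilon x)=m(a)+(-1)^{|\varepsilon|}\varepsilon\,\delta^m_ax$, so that
$\delta^\mu=\delta$.

\punkt Let $C_r(A,M)\{t\}$ be the space of convergent power series in $t\in\C^N$ with
coefficients in $C_r(A,M)$. Let $C(A,M)\{t\}$ be the intersection of these spaces
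over all $r$. The domain of convergence may shrink as $r$ grows. If we intersect only
over $r<R$, we say that we work {\bf in radius $R$}.

\punkt {\bf Definition.} {\it Let $S\subset(\C^N,0)$ be an analytic germ with ideal
$I$. A {\bf convergent quantization} $\X$ of $X$ over $S$ is a structure
$m=\mu+\xi$, where $\xi\in C^2(A,A)\{t\}$ is given modulo $I$, vanishes at $t=0$, and
satisfies $\cR(m)\equiv0\bmod I$.}

\smallskip
The linear term of $\xi$ defines the Kodaira-Spencer map from the tangent space of $S$
to $H^2(C(A,A))$. We shall identify the latter with $HT^2(X)$.

\subsection{Twisted complexes and functors}

\punkt For a graded Banach space $V$, let $\cB_V=\Hom(V,V\otimes A)$ be the endomorphism
algebra of the right module $V\otimes A$. A sequence of $k$ elements of $\cB_V$ composes
to a map $V\to V\otimes A^{\otimes k}$. Applying $\phi_k$ to this map extends any cochain
on $A$ to a cochain on $\cB_V$ with values in $\Hom(V,V\otimes M)$. The extension commutes
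with insertion and does not increase norms. Normalized cochains ignore the subalgebra
$\End V$, whose elements we also call scalars.

Let $\bar b:V\to V\otimes\bar A$ be the reduction of $b\in\cB_V^1$, and let
$\bar b^{(k)}:V\to V\otimes\bar A^{\otimes k}$ be its $k$-fold composite. The {\bf size} of
$b$ is $\limsup\|\bar b^{(k)}\|^{1/k}$. The size of a block triangular matrix is the largest
size of a diagonal block.

\punkt {\bf Definition.} {\it Let $s\in S$ be a point where the series $\xi$ converges in
$C_r$. A {\bf twisted complex} on $\X_s$ is a pair $(V,b)$ with $b\in\cB^1_V$ of size less
than $r$ and $m_s(b)=0$. It is {\bf finite} if $\dim V<\infty$.}

\smallskip
As usual, evaluating $m_s$ on triangular matrices makes twisted complexes into a unital
$A_\infty$-category with shifts and cones. Its morphism spaces are $\Hom(V',V\otimes A)$, with
differential induced by $\delta^{m_s}_{b\oplus b'}$. We define $D_r(\X_s)$ to be the idempotent
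completion of the homotopy category of finite twisted complexes. It is triangulated. The
category $D(\X_s)$ of the introduction is $D_r(\X_s)$ for a large fixed $r$.

\punkt Let $(A,m)$ and $(A',m')$ be as above. A cochain $f$ of degree $1$ on $A$ with values
in $\Hom(V,V\otimes A')$ is {\bf unital} if $f(a+\gamma)=f(a)+\gamma$. The cochain
\[
\cS(f)=L_mf+m'(f)
\]
is then normalized. Write $f_*$ for the derivative of $f$. The chain rule gives
\begin{equation}\label{eq:chain}
\begin{split}
L_m\cS(f)+\delta^{m'}_f\cS(f)&=L_{\cR(m)}f+\cR(m')(f),\\
\cS(f\circ e)&=\cS(f)(e)+f_*\cS(e).
\end{split}
\end{equation}

A {\bf functor} over $S$ is a unital $f$, given by a series in $t$ convergent in each norm
$\|\ \|_r$, with $\cS(f)\equiv0\bmod I$. We also use functors in radius $R$. A functor is
{\bf finite} if $\dim V<\infty$. An {\bf isomorphism} of quantizations is a functor $a+\lambda(a)$
with $V=\C$ and $\lambda|_{t=0}=0$. It is invertible by the implicit function theorem.

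A morphism of functors $\theta:g\to f$ is a normalized cochain for which the cone
$c=\left(\begin{smallmatrix}f&\theta\\0&g[1]\end{smallmatrix}\right)$ is a functor. It is an
{\bf equivalence} if, at $t=0$, there is a normalized cochain $k$ with $L_\mu k+\db k+[c,k]=1$.

A functor induces an $A_\infty$-functor $b\mapsto f_s(b)$ on finite twisted complexes. We have
\begin{equation}\label{eq:size}
\op{size}(b)<r\quad\Longrightarrow\quad \op{size}(f_s(b))\le\|\bar f_s\|_r .
\end{equation}
Indeed, the $k$-fold composite of $\bar f_s$ is a normalized cochain of norm at most
$\|\bar f_s\|_r^k$, and evaluation at $b$ is bounded on $C_r(A,M)$ uniformly in $M$.

\punkt \label{sss:kernel} An object $P\in\Dc(Y\times X)$ can be represented by a flat
superconnection $\db+\alpha$ on a trivial bundle with Banach fiber $\cH$
(Lemma~\ref{lem:free}). We also write $P$ for the resulting dg bimodule
\[
A_Y\otimes\cH\otimes A_X=V\otimes A_X,\qquad V=A_Y\otimes\cH .
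\]
Let $j:A_Y\to\End V$ be the left action. Then
\[
\Phi_P(a)=\db_Y+\alpha+j(a)
\]
is a functor between the undeformed algebras, namely tensor product with $P$. Its only
non-scalar term is $\alpha$. So by \eqref{eq:size} the size of its values is bounded
independently of the argument.

\subsection{Theorems A and B}

\punkt {\bf Theorem.}\label{thm:A} {\it Let $X$ be a compact complex manifold.
\begin{itemize}
\item[\bf(a)] There are a holomorphic germ $\kappa:(HT^2(X),0)\to(HT^3(X),0)$ without linear
term, and a convergent quantization over $S_X=\kappa^{-1}(0)$ whose Kodaira-Spencer map is the
identity. Every convergent quantization of $X$ is isomorphic to a pullback of it.
\item[\bf(b)] Over Artinian bases, convergent quantizations and $\star$-quantizations have
isomorphic deformation functors. The completion of $S_X$ is their hull, and $S_X$ is isomorphic
to the Kuranishi space of generalized complex structures.
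\item[\bf(c)] Every $\star$-quantization over $\C[[\hbar]]$ agrees, to any prescribed order, with
a convergent quantization over $(\C,0)$. In particular, each holomorphic Poisson bivector is the
Kodaira-Spencer class of such a quantization.
\item[\bf(d)] There is a constant $r_X$ with the following property. Let $\X$ be a convergent
quantization and $r'>r>r_X$. Then $D_r(\X_0)\simeq\Dc(X)$. For $s$ near $0$, the graded morphism
spaces of $D_r(\X_s)$ are finite dimensional, and $D_r(\X_s)\to D_{r'}(\X_s)$ is an equivalence.
\end{itemize}}

\punkt {\bf Theorem.}\label{thm:B} {\it Suppose that $X$ and $Y$ are compact and that
$P\in\Dc(Y\times X)$ defines a fully faithful transform $\Phi$. Let $\X$ be a convergent quantization
of $X$ over $S$.
\begin{itemize}
\item[\bf(a)] There are a convergent quantization $\Y$ of $Y$ over $S$ and a functor $f:\Y\to\X$
with $f|_{t=0}=\Phi_P$.
\item[\bf(b)] For any other such pair $(\Y',f')$ there are an isomorphism $e:\Y'\to\Y$ and an
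equivalence $f'\to f\circ e$ that is the identity at $t=0$.
\item[\bf(c)] For each large $r$ there is a neighborhood of $0\in S$ on which $f_s$ induces a fully
faithful functor $D_r(\Y_s)\to D_r(\X_s)$. If $\Phi$ is an equivalence, so are these functors.
\item[\bf(d)] If $\Phi$ is an equivalence and $\X$ is the family over $S_X$, then $\Y$ is induced by
an isomorphism $S_X\to S_Y$.
\end{itemize}}

\subsection{Plan of proof}

\punkt A {\bf multiplier} from $M$ to $M'$ is an expression
$q_ax=\sum q_{ij}(a^i,x,a^j)$, where $q_{ij}:A[1]^{\otimes i}\otimes M\otimes A[1]^{\otimes j}\to M'$
and $a^i$ stands for $i$ arguments equal to $a$. The norm $\|q\|_r=\sum\|q_{ij}\|r^{i+j}$ is
submultiplicative. The terms normalized and entire are used as for cochains. Multipliers act on cochains
by $(q\phi)(a)=q_a\phi(a)$. The commutator $[L_\psi,q]$ is again a multiplier, and it satisfies
\eqref{eq:loss}. Banach dg bimodules and entire multipliers form a dg category with differential
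$[d,\ ]$. A bimodule is {\bf entirely contractible} if it is contractible in this category.

\punkt {\bf Definition.} {\it An operator $\sH$ on normalized cochains is {\bf tame}, for $r$ in a given
open interval, if for each such $r$
\[
\|\sH\phi\|_r\le \op{const}\cdot\|\phi\|_r,\qquad
\|[L_\psi,\sH]\phi\|_r\le \op{const}\cdot\|\psi\|_r\|\phi\|_r
\]
for normalized $\psi,\phi$. A {\bf tame homotopy} is a tame $\sH$ of degree $-1$ with $[d,\sH]=1-\Pi$,
where $\Pi$ is a projector of finite rank, bounded on each $C_r$, with $d\Pi=\Pi d=0$.}

\smallskip
The second estimate, unlike \eqref{eq:loss}, has the same radius on both sides. By continuity it defines
$[L_\psi,\sH]\phi$ for all $\psi,\phi\in C_r$. Entire multipliers are tame.

\punkt {\bf Theorem.}\label{thm:coho} {\it
\begin{itemize}
\item[\bf(a)] The complex $C(A_X,A_X)$ has a tame homotopy for large $r$. Its cohomology is
$HT^\bullet(X)$.
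\item[\bf(b)] If $\Phi$ is fully faithful, the $A_Y$-bimodule
$N_P=\Cone(j:A_Y\to\End_{A_X}P)$ is entirely contractible.
\end{itemize}}

Section~\ref{sec:defo} derives Theorems~\ref{thm:A}(a) and \ref{thm:B}(a),(b) from this result.
Section~\ref{sec:coho} proves it, along with Theorem~\ref{thm:A}(b),(c). The remaining statements are
proved in Section~\ref{sec:fibers}.

\section{Generalities}\label{sec:gen}

\subsection{Cohesive modules}

\punkt A {\bf cohesive module} on a complex manifold $Z$ is a graded smooth bundle of finite rank with a flat
$\db$-superconnection. We use two facts from \cite{Bl,BSW}. Locally, a cohesive module is isomorphic to the
Dolbeault complex of a bounded complex of free $\cO_Z$-modules. For compact $Z$, taking sheaves of sections
identifies the homotopy category of cohesive modules with $\Dc(Z)$, compatibly with pullbacks and tensor
products.

A {\bf smooth complex} is a flat superconnection $\db+\alpha$ on a trivial bundle with graded Banach fiber
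$\cH$. Here $\alpha$ is a smooth form with values in $\End\cH$, and morphisms are smooth forms as well. Its
fiber at $z$ is the complex $(\cH,\alpha_0(z))$, where $\alpha_0$ is the part of form degree zero. On a compact
product $Y\times X$, expansion in eigenforms shows that $\alpha\in A_Y\otimes\End\cH\otimes A_X$.

\punkt {\bf Lemma.}\label{lem:free} {\it
\begin{itemize}
\item[\bf(a)] A smooth complex with contractible fibers is contractible.
\item[\bf(b)] A cohesive module $E$ on a compact manifold is homotopy equivalent to a smooth complex. The sum
$E\oplus E[1]$ is homotopy equivalent to one with $\dim\cH<\infty$.
\end{itemize}}

\pf (a) If $h$ contracts one fiber, then $h[\alpha_0,h]^{-1}$ contracts the nearby fibers. A partition of unity
gives a global $h$ with $[\alpha_0,h]=1$. The exact endomorphism $[\db+\alpha,h]$ is then unipotent.

(b) Choose a graded bundle $F$ with $E\oplus F$ trivial in each degree, and a $\db$-connection $\nabla$ on $F$.
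The superconnection $\left(\begin{smallmatrix}\nabla&1\\-\nabla^2&-\nabla\end{smallmatrix}\right)$ on
$F\oplus F[1]$ is flat and contractible. Adding it to $E\oplus E[1]$ proves the second claim. For the first, add to
$E$ the cone of the identity of the trivial bundle $\ell^1(\mathbb N,F\oplus E)$, and regroup the summands. \epf

\punkt {\bf Lemma.}\label{lem:reg} {\it Let $E$ be a cohesive module on $Y_1\times\dots\times Y_k\times Z$, with all
factors compact, and let $U\subset Z$ be open. Consider the complex of sections over
$Y_1\times\dots\times Y_k\times U$ that are smooth along $U$ and of class $A_{Y_1}\otimes\dots\otimes A_{Y_k}$ along
the other factors. Its subcomplex of smooth sections is quasi-isomorphic to it.}

\pf By Lemma~\ref{lem:free}(b) we may assume that the bundle is trivial. Let $h$ be the Hodge homotopy of $\db$
on $Y_i$. It preserves the class $A_{Y_i}$. The chain map $1-[\db+\alpha,h]$ is homotopic to the identity and gains
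one derivative along $Y_i$. A product of powers of these maps is therefore a homotopy inverse to the inclusion that
lowers the Sobolev indices by one. Apply the Mittag-Leffler lemma. \epf

\smallskip
In particular, the complexes $\Hom_{A_X}(E',E)$ between cohesive modules compute $\op{Ext}$ groups. They are Hilbert
complexes with finite dimensional cohomology, so they are homotopy equivalent to their cohomology.

\subsection{Finite models of kernels}

\punkt {\bf Lemma.}\label{lem:finite} {\it Let $P\in\Dc(Y\times X)$. There is a constant $r_P$ such that, in every
radius $R<\infty$, the functor $\Phi_P\oplus\Phi_P[1]$ is equivalent to a finite functor $e$ with
$\|\bar e\|_R<r_P$. On a finite twisted complex of norm less than $R$, this equivalence is a smooth homotopy
equivalence of smooth complexes.}

\pf Represent $P\oplus P[1]$ by $(\cH,\alpha)$ with $\dim\cH<\infty$. Put $V=A_Y\otimes\cH$ and $b=\alpha+j(a)$. Let
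$W\subset V$ be spanned by the eigenforms of the $\db$-Laplacian with eigenvalue at most $\nu^2$. Hodge theory gives a
retraction $(i,p,h)$ of $(V,\db_Y)$ onto $W$. The operator $h$ is bounded on $V$ uniformly in $\nu\ge1$, and has norm
$O(1/\nu)$ on each Sobolev space of fixed index.

Write $b=b_0+b_+$, where $b_0$ has form degree zero along $Y$. Then $(b_0h)^{n+1}=0$ for $n=\dim Y$. Moreover
$\|b_+h\|_R=O(1/\nu)$, since raising the form degree lowers the required Sobolev index. Hence
$\|(bh)^{n+1}\|_R=O(1/\nu)$, and $1+bh$ is invertible for large $\nu$. The perturbation lemma, applied to the differential
$L_\mu+\db_X+\db_Y$, gives the functor
\[
e=\db_Y+p(1+bh)^{-1}bi
\]
and the equivalence. The conditions $h^2=0$, $hi=0$, $ph=0$ show that $e$ is unital and that the other data are normalized.
After evaluation, $1+bh$ is smooth on $X$, and so is its inverse.

Give $W$ the $L^2$ norm. As an operator on $L^2$, $b$ is bounded independently of $\nu$, and $h$ has norm $O(1/\nu)$. Thus
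$e=\db_Y+pbi+O(1/\nu)$. Since $\db_Y$ and $pj(a)i$ are scalars, we may take $r_P=1+\|\alpha\|$, with the norm of
$A_X\otimes\End L^2$. \epf

\punkt {\bf Corollary.}\label{cor:FM} {\it For a cohesive module $E$ on $Y$, the smooth complex $E\otimes_{A_Y}P$ is homotopy
equivalent to a cohesive module. It represents the integral transform of $E$, functorially in $E$.}

\pf By Lemmas~\ref{lem:free} and \ref{lem:finite} it is a homotopy retract of a cohesive module, and $\Dc(X)$ is idempotent
complete. By Lemma~\ref{lem:reg} its sheaf of sections is quasi-isomorphic to the direct image of the Dolbeault complex of
$p_Y^*E\otimes P$. \epf

\section{Deformation theory}\label{sec:defo}

In this section we assume Theorem~\ref{thm:coho}.

\subsection{Kuranishi's method for tame homotopies}

Kuranishi's equation $\xi+\sH L_\xi\xi=t$ loses radius at each iteration. We use an equation in which $L_\xi$ occurs only inside
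commutators. The price is an infinite sequence of auxiliary unknowns.

\punkt Let $r$ range over an open interval. Write $C_r=C_r(A,M)$ and $C\{t\}=\bigcap_rC_r\{t\}$. Let $\delta$ be a multiplier of degree
$1$ on $M$, with finite norms, such that $\delta_{a+\gamma}=\delta_a+[\gamma,\ ]$. Suppose that $d=L_\mu+\delta$ has square zero and has a
tame homotopy $\sH$. Suppose given holomorphic germs at the origin, compatible as $r$ varies,
\[
\xi(t,x)\in C^2_r(A,A),\qquad F(t,x)\in C_r^{p+1}\qquad(t\in\C^N,\ x\in C^p_r),
\]
such that $\xi$, $F$ and $\partial F/\partial x$ vanish at the origin. For $x\in C^p\{t\}$ with $x(0)=0$, put
\[
\nabla=d+L_\xi,\qquad \cR=\cR(\mu+\xi),\qquad \cE=\nabla x+F.
\]
Let $I\subset\C\{t\}$ be an ideal. Assume that for every such $x$,
\begin{equation}\label{eq:hyp}
\cR\equiv\ell\,\cE,\qquad \nabla\cE\equiv L_\cR x+G\cE\pmod I .
\end{equation}
Here $\ell$ and $G$ are linear operators, bounded in each norm $\|\ \|_r$, and $G$ is holomorphic in $t$ with $G(0)=0$.

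\punkt {\bf Proposition.}\label{prop:solve} {\it Let $y(t)$ be a germ with values in $\Pi C^p$ and $y(0)=0$. There is $x\in C^p\{t\}$, with
$x(0)=0$ and $\Pi x=y$, such that $\cE$ vanishes modulo the ideal generated by $I$ and the coordinates of $\Pi\cE$. If $F=0$, then
$x=y+O(t^2)$.}

\pf Put $\Theta_\psi=[\delta,L_\psi]$. For normalized $\psi$ this is a normalized multiplier, with
$\|\Theta_\psi\|_r\le\op{const}\cdot\|\psi\|_r$. From $L_m^2=L_\cR$ and $[\nabla,\nabla^2]=0$ we get
\[
\nabla^2=L_\cR+\Theta_\xi,\qquad[\nabla,\Theta_\xi]=-\Theta_\cR.
\]

\emph{The equation.} Let $Z_r$ be the space of sequences $z=(z_j)_{j\ge0}$ in $C_r$ with $\sum2^j\|z_j\|_r<\infty$. Put $z_{-1}=0$ and
\[
(\cN z)_j=[\nabla,\sH]z_j-z_{j+1}-\sH\Theta_\xi\sH z_{j-1}.
\]
Since $[\nabla,\sH]=1-\Pi+[L_\xi,\sH]$, the operator $\cN$ is bounded on $Z_r$ and depends holomorphically on $\xi\in C^2_r(A,A)$.

For $\xi=0$, the map $z\mapsto(\Pi z_0,\cN z)$ is an isomorphism $Z_r\to\Pi C\oplus Z_r$ in each degree. Indeed, on sequences in $\ker\Pi$ it is
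the identity minus a shift of norm $1/2$. On sequences in $\op{im}\Pi$ it is $z\mapsto(z_0,(-z_{j+1})_j)$. By the implicit function theorem the system
\begin{equation}\label{eq:system}
\Pi z_0=y,\qquad\cN z+(\sH F,0,0,\dots)=0,\qquad x=z_0
\end{equation}
has a unique small solution $z\in Z_r\{t\}$. By uniqueness it is the same series for all $r$. So the computations below, which lose radius, are legitimate.
Linearizing \eqref{eq:system} gives the last assertion.

\emph{The errors.} Put $w_0=\cE$ and $w_j=\nabla z_j-\Theta_\xi\sH z_{j-1}$ for $j\ge1$. By \eqref{eq:loss}, $w\in Z_r\{t\}$ for all $r$. The second equation in
\eqref{eq:system} reads
\begin{equation}\label{eq:tower}
\sH w_j+\nabla\sH z_j=z_{j+1}\qquad(j\ge0).
\end{equation}
Applying $\nabla$ gives
\[
\nabla\sH w_j+L_\cR\sH z_j=w_{j+1}.
\]
For $j\ge1$, using \eqref{eq:tower} again,
\begin{align*}
\nabla w_j&=L_\cR z_j+\Theta_\xi z_j+\Theta_\cR\sH z_{j-1}-\Theta_\xi\nabla\sH z_{j-1}\\
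&=L_\cR z_j+\Theta_\cR\sH z_{j-1}+\Theta_\xi\sH w_{j-1}.
\end{align*}
These two identities, and \eqref{eq:hyp} for $j=0$, yield
\begin{align*}
(\cN w)_0&\equiv[\sH,L_\cR]z_0+\sH Gw_0\pmod I,\\
(\cN w)_j&=[\sH,L_\cR]z_j+\sH\Theta_\cR\sH z_{j-1}\qquad(j\ge1).
\end{align*}
Substitute $\cR\equiv\ell w_0$. By tameness, the right side is congruent modulo $I$ to $\cN'w$, where $\cN'$ is a bounded operator on $Z_r$, holomorphic in $t$ and zero at
$t=0$. The map $w\mapsto(\Pi w_0,(\cN-\cN')w)$ is thus invertible on $Z_r\{t\}$, compatibly for all $r$. Our $w$ is sent to $(\Pi\cE,0)$ modulo $I$. The claim follows. \epf

\subsection{Proof of Theorem~\ref{thm:A}(a)}

\punkt {\bf Existence.} Identify $\Pi C^2(A,A)$ with $HT^2(X)$, and let $t$ range over this space. Apply Proposition~\ref{prop:solve} with $M=A$, $\xi=x$, $F=0$, $I=0$ and
$y=t$. Then $\cE=\cR$, and \eqref{eq:hyp} holds by \eqref{eq:bianchi}. We get $\xi_t=t+O(t^2)$ such that $\cR$ vanishes modulo the coordinates of $\kappa=\Pi\cR=\Pi L_\xi\xi$. This
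is the required family $m_t$.

\punkt {\bf Completeness.} Let $m'=\mu+\xi'$ be a quantization over a germ with coordinates $t'$ and ideal $I'$. We seek a functor $f=a+\lambda$ from $m'$ to $m_t$. Its equation is
\[
\cE=\cS(f)=(d+L_{\xi'})\lambda+\lambda^2-\xi'+\xi_t(a+\lambda).
\]
By \eqref{eq:chain}, condition \eqref{eq:hyp} holds with $\ell=0$ for the parameters $(t',t)$ and the ideal $(I',\kappa)$. Proposition~\ref{prop:solve} with $y=0$ gives $\lambda(t',t)$.
Up to terms of second order, $\Pi\cE=t-\Pi\xi'$. So the equation $\Pi\cE=0$ has a holomorphic solution $t=\tau(t')$. After substituting it, $\cE$ vanishes modulo $J=(I',\kappa\circ\tau)$.

Let $\mathfrak m\subset\C\{t'\}$ be the maximal ideal, and apply $\Pi$ to the first identity in \eqref{eq:chain}. Since $\Pi d=0$, the left side has coordinates in $\mathfrak mJ$. The right side is
$\kappa\circ\tau$ modulo $I'+\mathfrak mJ$. Hence $J=I'$ by Nakayama's lemma. Thus $\tau$ maps the given germ to $S_X$, and $f$ is an isomorphism from $m'$ to $\tau^*m$. \epf

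\subsection{Extension of functors}

\punkt {\bf Proof of Theorem~\ref{thm:B}(a).} Let $m'=\mu+\xi'$ define $\X$. We seek $m=\mu+\xi$ on $A_Y$ and $f=\Phi_P+\lambda$. With $\nabla=d+L_\xi$,
\begin{equation}\label{eq:lift}
\cS(f)=\nabla\lambda-j\xi+\lambda^2+\xi'(\alpha+\lambda).
\end{equation}
View $x=(\xi,\lambda)$ as a cochain of degree $1$ with values in $N_P$, with the convention $\nabla x=(-\nabla\xi,\nabla\lambda-j\xi)$. Then
\[
\cE=(-\cR,\cS(f))=\nabla x+F,\qquad F=(0,\lambda^2+\xi'(\alpha+\lambda)).
\]
We have $L_\cR f=-j\cR+L_\cR\lambda$, and $\delta^{m'}_f-\delta$ is a normalized multiplier vanishing at $t=0$. So \eqref{eq:hyp} follows from \eqref{eq:bianchi} and \eqref{eq:chain}. By
Theorem~\ref{thm:coho}(b) there is a tame homotopy with $\Pi=0$. Proposition~\ref{prop:solve} gives $\cE\equiv0\bmod I$. \epf

\punkt {\bf Lemma.}\label{lem:factor} {\it Let $f:\Y\to\X$ be either a functor as in Theorem~\ref{thm:B}(a) or an identity functor. Let $\mathbb Z$ be a convergent quantization of a third manifold over
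$S$. In radius $R\le\infty$, suppose given a functor $g:\mathbb Z\to\X$, a finite functor $e_0:\mathbb Z_0\to\Y_0$, and an equivalence $\theta_0:g|_{t=0}\to f|_{t=0}\circ e_0$. Then $e_0$ and $\theta_0$ extend,
in radius $R$, to a finite functor $e:\mathbb Z\to\Y$ and an equivalence $\theta:g\to f\circ e$.}

\pf Let $m''$ define $\mathbb Z$. Put $e=e_0+\lambda$, $\theta=\theta_0+\vartheta$ and $x=(\lambda,\vartheta)$. Let $c$ be the cone of $\theta$. By \eqref{eq:chain},
\[
\cS(c)\equiv\begin{pmatrix}f_*\cS(e)&\mathcal T\\0&0\end{pmatrix}\pmod I
\]
for a cochain $\mathcal T$. Put $\cE=(\cS(e),\mathcal T)$. Apart from the term $L_{m''}x$, it is obtained by substituting $x$ in given series. So it has the form $\nabla x+F$, where $d$ is its linearization at the origin.
The first identity in \eqref{eq:chain}, for $e$ and for $c$, gives \eqref{eq:hyp} with $\ell=0$.

Up to shift, $d$ is the differential of the cone of the chain map $\lambda\mapsto j(\lambda)\theta_0$. Here $j=\id$ if $f=\id$. Let $q$ be an entire contraction of $\Cone(j)$. By the chain rule, $q_{e_0(a)}$ contracts the
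cone of $\lambda\mapsto j(\lambda)$. Multiplication by $\theta_0$ is also a homotopy equivalence through normalized multipliers. Hence $d$ has a contraction given by a normalized multiplier in radius $R$. It is a tame homotopy with
$\Pi=0$, and Proposition~\ref{prop:solve} applies. \epf

\smallskip
Taking $g=f'$, $e_0=\id$, $\theta_0=1$ and $R=\infty$ proves Theorem~\ref{thm:B}(b).

\section{Computation of cohomology}\label{sec:coho}

\subsection{The diagonal}

Let $A=A_X$. Let $K=(\cH,\alpha)$ be a smooth complex on $X\times X$ obtained by Lemma~\ref{lem:free}(b) from a cohesive model of $\cO_\Delta$. The counit $\mathbb L\Delta^*\cO_\Delta\to\cO_X$ gives a map of dg bimodules
\[
\res:K=A\otimes\cH\otimes A\to A.
\]
Near a point of the diagonal, $K$ is homotopy equivalent to the Dolbeault complex of the Koszul complex of $z-w$. Here $z,w$ are the same coordinates on the two factors. Under this equivalence $\res$ becomes restriction to the diagonal,
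times a holomorphic unit that we may take to be $1$. Put $N=\Cone(\res)$. Let $\End_AN$ be its algebra of right-linear endomorphisms. The left action makes it an $A$-bimodule.

\punkt {\bf Proposition.}\label{prop:diag} {\it The dg algebra $C(A,\End_AN)$ is acyclic. Thus there is an entire cochain $\sh$ with values in $\End_AN$ such that $d\sh=1$.}

\pf By the Mittag-Leffler lemma it is enough to solve $d\sh=1$ in $C_r$ for each $r$.

\emph{Step 1: localization.} Let $U\Subset\Omega$ be small closed coordinate balls centered at a point $0\in X$. By Lemma~\ref{lem:free}(a), $K$ has a smooth contraction $k$ off the diagonal. Choose a function $\chi(z)$, supported inside
$\Omega$ and equal to $1$ near $U$. On $X\times U$ the endomorphism $1-[\db+\alpha,(1-\chi)k]$ is homotopic to the identity and is supported where $z\in\op{supp}\chi$. It gives a homotopy inverse to restriction from $X\times U$ to
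$\Omega\times U$. Therefore $N\otimes_AA_U$ is homotopy equivalent, as an $(A,A_U)$-bimodule, to
\[
N_{\Omega,U}=\Cone\bigl(A_\Omega\otimes\wedge^\bullet\C^n\otimes A_U\to A_U\bigr),
\]
where the source has differential $\db+\iota_{z-w}$.

\emph{Step 2: a right-linear contraction.} Fix one ball $\Omega_1$, and let $E_0=(A_{\Omega_1}\otimes\wedge^\bullet\C^n,\db+\iota_z)$. By the argument of Step~1 and Lemma~\ref{lem:reg}, $E_0$ computes the cohomology of the skyscraper sheaf at $0$.
The constant $1$ is a non-zero class, as evaluation at $0$ shows. So the Hilbert complex $E_0/\C$ has a contraction $h_0$. On a small ball $U_1$, the operator $h_0(1-[\iota_w,h_0])^{-1}$ is holomorphic in $w$. It contracts the quotient of
$E_0\otimes A_{U_1}$, with differential $\db+\iota_{z-w}$, by the subcomplex $1\otimes A_{U_1}$. This subcomplex maps isomorphically to $A_{U_1}$. Hence $N_{\Omega_1,U_1}$ has a right-linear contraction $h$. Replacing $h$ by $hdh$, we have $h^2=0$.

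\emph{Step 3: dilation.} Let $0<\tau<1$, and take $\Omega=\tau\Omega_1$ and $U=\tau U_1$. Dilate both variables and rescale the Koszul generators. This identifies $N_{\Omega,U}$ with $N_{\Omega_1,U_1}$, on which $a\in A$ now acts through its pullback $\tau^*a$.
Let $a(0)$ be the value at $0$ of the part of $a$ of form degree zero. We claim that
\begin{equation}\label{eq:dilate}
\|\tau^*a-a(0)\|_{A_{\Omega_1}}\le\op{const}\cdot\tau\|a\|.
\end{equation}
Indeed, a derivative of order $k>n$ acquires the factor $\tau^{k-n}$ in the $L^2$ norm. Derivatives of order $k\le n$ are bounded pointwise, as $l>3n$, and acquire the factor $\tau^k$. Forms of positive degree acquire a further factor $\tau$. The remaining term is
estimated by the mean value theorem.

By the perturbation lemma, the series
\[
\sh_U(a)=\sum_k(-1)^kh\bigl((\tau^*a)h\bigr)^k
\]
solves $d\sh_U=1$. As $h^2=0$, it is normalized, and we may replace $\tau^*a$ by $\tau^*a-a(0)$. By \eqref{eq:dilate} it lies in $C_r$ once $\tau$ is small. By Step~1 we obtain a solution, again denoted $\sh_U$, for $N\otimes_AA_U$.

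\emph{Step 4: gluing.} Cover $X$ by the interiors of finitely many such balls $U_i$, and take a partition of unity $\rho_i$. Acting by $\rho_i$ on the right, we get a cochain $\sh'=\sum\rho_i\sh_{U_i}$ with values in $\End_AN$. Then
$d\sh'=1+\sum\db\rho_i\,\sh_{U_i}$. The sum is nilpotent, because the $\sh_{U_i}$ are right-linear. So $\sh=\sh'(d\sh')^{-1}$ is a solution. \epf

\punkt \label{sss:conseq} We record three consequences.

First, $\res$ is an equivalence of functors $\Phi_K\to\id$.

Second, for a Banach dg bimodule $M$, the multiplier $\sh\otimes1$ contracts the cone of $K\otimes_AM\to M$. Since $A$ is graded commutative, the same argument applies on the other side. So $M$ and $K\otimes_AM\otimes_AK$ are homotopy equivalent through entire multipliers.

Third, $C(A,N)$ is acyclic. The map $\res$ has a right-linear section, so $C(A,K)\to C(A,A)$ is surjective with acyclic kernel. Hence there is
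\[
u\in C^0(A,K),\qquad du=0,\qquad\res u=1.
\]

\subsection{The tame homotopy}

Let $M$ be a Banach dg bimodule. For $\phi\in C_r(A,M)$ and $r>\|\alpha\|$, the value $\phi(\Phi_K)=\phi(\alpha)$ defines a bimodule map $K\to K\otimes_AM$. We obtain chain maps
\begin{align*}
\ev&:C_r(A,M)\to\Hom_{A,A}(K,M),&\ev(\phi)&=\res\circ\,\phi(\alpha),\\
u^*&:\Hom_{A,A}(K,M)\to C(A,M),&u^*\theta&=\theta\circ u.
\end{align*}

\punkt {\bf Proposition.}\label{prop:ev} {\it There is an operator $\sH_1$, tame for $r>\|\alpha\|$, with $[d,\sH_1]=1-u^*\ev$. The map $\ev u^*$ is homotopic to the identity.}

\pf Let $\varepsilon$ have degree $1$, and put $c=\left(\begin{smallmatrix}\Phi_K(a)&\varepsilon u(a)\\0&a\end{smallmatrix}\right)$. The equation $du=0$ says that $\cS(c)=0$. By the chain rule,
\[
(d\phi)(c)=L_\mu(\phi(c))+d_M\phi(c)+[c,\phi(c)].
\]
Write $\varepsilon\phi^\flat$ for the corner of $\phi(c)$. The cochain
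\[
\phi^\flat=\sum_{i,j}\pm\phi_{i+j+1}(\alpha^i,u,a^j)
\]
is normalized and takes values in $K\otimes_AM$. The corner of the preceding identity reads
\begin{equation}\label{eq:corner}
(d\phi)^\flat+d(\phi^\flat)=u\otimes\phi-\phi(\alpha)u .
\end{equation}
So $\sH_1\phi=\res\phi^\flat$ satisfies the homotopy formula. Summing a geometric series over $i$ gives $\|\phi^\flat\|_r\le(r-\|\alpha\|)^{-1}\|u\|_r\|\phi\|_r$.

Now compare $L_\psi(\phi^\flat)$ with $(L_\psi\phi)^\flat$. The terms in which $\psi$ is inserted among the final arguments $a^j$ occur in both, and they cancel in the commutator. The remaining terms have the forms
\[
\phi(\alpha^i,L_\psi u,a^j),\qquad\phi(\alpha^i,\psi^\flat,a^j),\qquad\phi(\alpha^i,\psi(\alpha),\alpha^{i'},u,a^j).
\]
The norms of $L_\psi u$, $\psi^\flat$ and $\psi(\alpha)$ are at most $\op{const}\cdot\|\psi\|_r$; for the first we use that $u$ is entire. The sums over $i,i'$ are geometric with ratio $\|\alpha\|/r$. So $\sH_1$ is tame.

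Finally, $\ev(u^*\theta)=\theta\circ\ev(u)$, and $\res\circ\ev(u)=\ev(1)=\res$. It remains to see that $\res:\Hom_{A,A}(K,K)\to\Hom_{A,A}(K,A)$ is a quasi-isomorphism, for then $\ev(u)$ is homotopic to the identity. Replace $K$ by its cohesive model and use
Lemma~\ref{lem:reg} to pass to smooth sections. We get a map of bounded complexes of fine sheaves. It is a quasi-isomorphism by the local Koszul description. \epf

\punkt The complex $\Hom_{A,A}(K,A)$ is homotopy equivalent to the sections of a cohesive module on $X$. So it has a retraction $(i,p,h)$ onto its finite dimensional cohomology. Put
\[
\sH=\sH_1+u^*h\ev,\qquad\Pi=u^*ip\ev .
\]
Then $[d,\sH]=1-\Pi$, and $\Pi$ is a projector because $p\ev u^*i=1$. The operator $u^*h\ev$ is tame by \eqref{eq:loss}: the image of $u^*$ is entire, and $\ev$ is bounded in a smaller radius. This proves the first assertion of Theorem~\ref{thm:coho}(a).

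\subsection{Comparison with formal quantizations}\label{ss:formal}

\punkt Let $\mathfrak d$ be the Dolbeault complex of the sheaf of normalized holomorphic polydifferential operators. Its elements are cochains on the smooth Dolbeault algebra. The dg Lie algebra $\mathfrak d[1]$ controls $\star$-quantizations by stacks of algebroids
\cite{BGNT,CH}. By formality \cite{Ko1,CDH}, it is $L_\infty$ quasi-isomorphic to the Dolbeault dg Lie algebra of polyvector fields. On cohomology this is the Hochschild-Kostant-Rosenberg isomorphism.

\punkt {\bf Proposition.} {\it The dg Lie algebras $C(A,A)[1]$ and $\mathfrak d[1]$ are $L_\infty$ quasi-isomorphic.}

\pf Let $A_{l'}\subset A$ be the Sobolev algebra of index $l'\ge l$, and put $\mathfrak c=\varinjlim_{l'}C(A_{l'},A)$. There are chain maps
\[
\mathfrak d\longrightarrow\mathfrak c\longleftarrow C(A,A).
\]
Proposition~\ref{prop:ev} applies to each $A_{l'}$ with $M=A$, and the target of $\ev$ does not depend on $l'$. So the right arrow is a quasi-isomorphism.

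The composite of the left arrow with $\ev$ comes from a map of complexes of fine sheaves on $X$. By the computation that gave \eqref{eq:corner}, this map is unchanged up to homotopy when $K$ is replaced locally by the Koszul complex. There $\alpha=\sum(z_i-w_i)\iota_i$, and
$\partial_{i_1}\otimes\dots\otimes\partial_{i_k}$ is sent to $\pm\iota_{i_1}\cdots\iota_{i_k}$. By the Hochschild-Kostant-Rosenberg theorem the left arrow is a quasi-isomorphism too.

Consider triples $(\xi',\xi,\lambda)\in\mathfrak d^2\oplus C^2(A,A)\oplus\mathfrak c^1$ with coefficients in nilpotent graded commutative algebras. Put $m'=\mu+\xi'$ and $m=\mu+\xi$, and regard $a+\lambda$ as a map from $m'$ to $m$. By \eqref{eq:bianchi} and \eqref{eq:chain}, the
formal vector field $(-\cR(m'),-\cR(m),\cS(a+\lambda))$ has square zero. It defines the usual $L_\infty$-algebra of a morphism. Its projections to $\mathfrak d[1]$ and $C(A,A)[1]$ are strict and surjective. Their kernels are shifted cones of the two arrows, so they are acyclic. \epf

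\smallskip
This completes the proof of Theorem~\ref{thm:coho}(a).

\punkt {\bf Proof of Theorem~\ref{thm:A}(b),(c).} Over an Artinian base, convergent quantizations are the Maurer-Cartan elements of $C(A,A)[1]$, and isomorphisms are the gauge transformations. So the deformation functors agree. Let $\Lambda$ be their hull. Our family gives a map
$\Lambda\to\widehat\cO_{S_X}$. Completeness gives maps $\widehat\cO_{S_X}\to\Lambda/\mathfrak m^k$ for $k\ge2$. All these maps are bijective on tangent spaces, hence surjective. Comparing lengths shows that $\Lambda\simeq\widehat\cO_{S_X}$.

The generalized complex Kuranishi space \cite{Gu} is the Kuranishi space of the Dolbeault algebra of polyvector fields. Its completion is also $\Lambda$, by formality and \cite{GM}. Analytic germs with isomorphic completions are isomorphic \cite{Ar}. This proves (b).

A $\star$-quantization over $\C[[\hbar]]$ is induced by a formal arc in $S_X$. By \cite{Ar}, this arc agrees to any given order with a convergent one. A Poisson bivector $\pi$ gives the Maurer-Cartan element $\hbar\pi$, and hence a $\star$-quantization with first order class $\pi$. This proves (c). \epf

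\subsection{Proof of Theorem~\ref{thm:coho}(b)}

Now let $A=A_Y$, and let $K$ be the model of the diagonal of $Y$. By \ref{sss:conseq} it is enough to contract the bimodule
\[
K\otimes_AN_P\otimes_AK=A\otimes(\cH\otimes N_P\otimes\cH)\otimes A .
\]
It comes from a smooth complex on $Y\times Y$. By Lemma~\ref{lem:free}(a) it is enough to contract the fiber at each point $(y,y')$. Let $E$ be a cohesive model of $K|_{\{y\}\times Y}$, and let $E'$ be the dual of a cohesive model of $K|_{Y\times\{y'\}}$. The fiber is homotopy
equivalent to the cone of
\[
\Hom_{A_Y}(E',E)\longrightarrow\Hom_{A_X}(E'\otimes_{A_Y}P,\,E\otimes_{A_Y}P).
\]
By Lemma~\ref{lem:reg} and Corollary~\ref{cor:FM}, both sides are homotopy equivalent to their cohomology, and the map on cohomology is induced by $\Phi$. It is bijective by hypothesis. So the cone is contractible. \epf

\section{The categories at non-zero parameters}\label{sec:fibers}

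In this section every inversion is performed on cochains or multipliers, before they are evaluated on a twisted complex. This makes the neighborhoods of $0\in S$ independent of the objects. Note that a term of the form $L_m\phi$ vanishes on every twisted complex, since $m(b)=0$.

\subsection{Proof of Theorem~\ref{thm:A}(d)}

\punkt {\bf Lemma.}\label{lem:open} {\it Let $\theta:g\to f$ be an equivalence of functors over $S$ in radius $R$, and let $r<R$. For $s$ near $0$, the morphism $\theta_s(b)$ is a homotopy equivalence for every finite twisted complex $b$ of size less than $r$.}

\pf Let $c$ be the cone, and $k$ its contraction at $t=0$. Then $L_mk+\delta^{m'}_ck=1+\eta$, where $\eta$ is normalized and $\|\eta\|_r=O(s)$. So $1+\eta(b)$ is an exact endomorphism of $c_s(b)$. Write $*$ for the binary composition of endomorphisms of $c$. The operator $x\mapsto\eta*x$ on $C_r$
has norm $O(s)$. For small $s$ the series $v=1-\eta+\eta*\eta-\eta*(\eta*\eta)+\cdots$ therefore converges in $C_r$. Its value $v(b)$ is closed, and $(1+\eta(b))*v(b)=1$. So the identity of $c_s(b)$ is exact. \epf

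\punkt {\bf The central fiber.} Let $r_X=r_K$ be the constant of Lemma~\ref{lem:finite} for the diagonal. By Lemma~\ref{lem:reg}, $\Dc(X)$ embeds fully faithfully in the homotopy category of twisted complexes of arbitrary size. By Lemma~\ref{lem:free}(b), each of its objects is a retract of a finite
twisted complex. Conversely, let $b$ be any finite twisted complex. Apply Lemma~\ref{lem:finite} to $\Phi_K\simeq\id$ with $R>\|b\|$. It shows that $b$ is a retract of a finite smooth complex of size less than $r_X$. Hence $D_r(\X_0)\simeq\Dc(X)$ for $r>r_X$. By Corollary~\ref{cor:FM}, these
equivalences identify $\Phi_P$ with the integral transform.

\punkt {\bf Independence of $r$.} Take $R>r'$ and a finite functor $e_0$ equivalent to $\id\oplus\id[1]$, with $\|\bar e_0\|_R<r_X$. Lemma~\ref{lem:factor} with $f=\id$ extends it over $S$. For small $s$ we have $\|\bar e_s\|_{r'}<r$. By \eqref{eq:size} and Lemma~\ref{lem:open}, each finite twisted
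complex $b$ of size less than $r'$ is a retract of $e_s(b)$, whose size is less than $r$. So $D_r(\X_s)\simeq D_{r'}(\X_s)$.

Isomorphic quantizations therefore have equivalent nearby fibers. Indeed, an isomorphism and its inverse send $D_r$ to $D_{r+1}$, and their composites are the inclusions.

\punkt {\bf Finiteness.} Let $h$ be the Hodge homotopy on $A$, viewed as a multiplier, and put $\sigma=1-[d,h]$. Then $\sigma_a$ is the harmonic projector minus $[\op{ad}a,h]$. Multiplication by a form of positive degree is a compact operator on $A$. The remaining part of $[\op{ad}a,h]$ lowers the
form degree. So $\sigma^{n+1}_b$ is compact for every finite $b$.

Put $q=h(1+\sigma+\dots+\sigma^n)$. Then
\[
[L_m+\delta^m,q]=1+\eta-\sigma^{n+1},
\]
where $\eta$ is a normalized multiplier with $\|\eta\|_r<1$ for small $s$. Evaluate on $b\oplus b'$. Since $1+\eta$ is invertible, the complex of morphisms from $b'$ to $b$ has a null-homotopic Fredholm endomorphism. Composing the homotopy with a parametrix shows that the identity is homotopic to a
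compact operator. So the cohomology is finite dimensional. \epf

\subsection{Proof of Theorem~\ref{thm:B}(c),(d)}

\punkt {\bf The functor.} Take $r$ larger than $r_X$, $r_Y$, $r_P$ and the norm of the form $\alpha$ in \ref{sss:kernel}, and take $R>r$. By \eqref{eq:size}, for small $s$ the functor $f_s$ sends finite twisted complexes of size less than $r$ to twisted complexes of size less than $r$. Apply
Lemma~\ref{lem:factor} to the identity of $\X$, to $g=f\oplus f[1]$, and to the finite model of Lemma~\ref{lem:finite}. With Lemma~\ref{lem:open}, this shows that each $f_s(b)$ is a retract of a finite twisted complex of size less than $r$. We obtain an exact functor $\Phi_s:D_r(\Y_s)\to D_r(\X_s)$.

\punkt {\bf Full faithfulness.} The multipliers $\delta^m$, $f_*$ and $\delta^{m'}_f$ assemble to a multiplier $\delta_s$ on $N_P$. Evaluated on $b\oplus b'$, it gives the differential of the cone of
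\[
\Hom(b',b)\longrightarrow\Hom(f_s(b'),f_s(b)).
\]
The difference $\delta_s-\delta_0$ is normalized, of norm $O(s)$. Let $q$ be an entire contraction of $N_P$. Then $[L_m+\delta_s,q]=1+\eta$, with $\eta$ normalized and $\|\eta\|_r<1$ for small $s$. So for all $b,b'$ the cone has an invertible null-homotopic endomorphism. Hence it is acyclic.

\punkt {\bf Essential surjectivity.}\label{sss:surj} Suppose that $\Phi$ is an equivalence. By \cite[Section~5.2]{ABP}, the right adjoint of a fully faithful transform has a coherent kernel, and this kernel is a left inverse under convolution. Let $Q$ be the kernel of the right adjoint of $\Phi$.
Applying the same fact to $Q$ shows that $Q$ is a two-sided inverse of $P$. Apply Corollary~\ref{cor:FM} to the structure sheaf of $Y$ and the tensor product of $Q$ and $P$ on $Y\times(X\times X)$. It shows that $Q\otimes_{A_Y}P$ is homotopy equivalent to the model of the diagonal of $X$. By
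\ref{sss:conseq}, $\Phi_P\circ\Phi_Q$ is equivalent to the identity.

Assume also $r>r_Q$. Lemma~\ref{lem:finite} gives a finite functor $e_0:\X_0\to\Y_0$ in radius $R$, with $\|\bar e_0\|_R<r$, and an equivalence $\theta_0:\id\oplus\id[1]\to\Phi_P\circ e_0$. Extend both by Lemma~\ref{lem:factor}. For small $s$, Lemma~\ref{lem:open} shows that each finite twisted complex
$b$ on $\X_s$ of size less than $r$ is a retract of $\Phi_s(e_s(b))$. The functor $\Phi_s$ is fully faithful and its source is idempotent complete. So it is an equivalence. This proves (c).

\punkt {\bf The bases.} Let $\varphi:S_X\to S_Y$ induce $\Y$. Suppose that $d\varphi(v)=0$, and let $\xi'_v,\xi_v$ be the derivatives of the two families along $v$. Then $\xi_v$ is exact. By \eqref{eq:lift}, $\xi'_v(\Phi_P)$ is exact, and so is $\xi'_v(\Phi_P\circ e_0)$. Evaluating $\xi'_v$ on the cone of
$\theta_0$ shows that this class corresponds to $\xi'_v(\id\oplus\id[1])$. Thus $\xi'_v$ is exact in radius $R$, and $v=\Pi\xi'_v=0$. So $\varphi$ is a closed embedding. By symmetry $S_Y$ embeds in $S_X$. A surjective endomorphism of a Noetherian ring is bijective, so $\varphi$ is an isomorphism. \epf

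\subsection{Examples}

\punkt A holomorphic family of complex structures over a disc is given by forms $\varphi(s)$ of type $(0,1)$ with values in $T_X$. The cochain $\xi(a)=-\varphi(s)\mathbin{\lrcorner}\partial a$ is bounded on $A_X$, because it raises the form degree. It defines a convergent quantization whose fibers are the
Sobolev Dolbeault algebras of the manifolds $X_s$. So $D_r(\X_s)\simeq\Dc(X_s)$ for $r>r_{X_s}$. Similarly, a $\db$-closed $(0,2)$-form $\beta$ gives the constant cochain $\xi=s\beta$. This is the curved algebra attached to a gerbe in \cite{Bl}. Theorem~B carries both kinds of families to any
Fourier-Mukai partner.

\punkt For a K3 surface, projective or not, $HT^3=0$. So $S_X$ is smooth of dimension $22$. For a complex torus of dimension $g$, the algebra of polyvector fields is quasi-isomorphic to its abelian subalgebra of invariant elements. So $S_X$ is smooth of dimension $g(2g-1)$. In both cases every
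Fourier-Mukai equivalence extends in all directions at once.

\punkt As in the formal theory \cite{LV}, a given object need not extend to the nearby fibers. A finite twisted complex $b$ with $\op{Ext}^2(b,b)=0$ does extend, by Proposition~\ref{prop:solve} with $A=\C$ and $\cE=m_t(b+x)$. Theorem~B with $Y$ a point shows that every exceptional object of $\Dc(X)$ extends to an
exceptional object of each nearby fiber.

\end{document}
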